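\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Act}{\mathcal{A}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumptions}

\title{Torsion contactomorphisms and the Weinstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Weinstein conjecture for every closed contact manifold, of any dimension, which has a non-trivial contactomorphism of finite order that is contact isotopic to the identity. In particular, the conjecture holds in the presence of any non-trivial contact circle action. The contact form need not be invariant. We also show that the identity component of the contactomorphism group is torsion-free for hypertight manifolds whose fundamental groups have trivial center.
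\end{abstract}

\maketitle
\numberwithin{equation}{subsection}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is Reeb dynamics on closed contact manifolds $(M,\xi)$ with symmetry. The Weinstein conjecture \cite{We} predicts that every contact form for $\xi$ has a closed Reeb orbit. Taubes \cite{Ta} proved it when $\dim M=3$. In higher dimensions it is known for particular classes, such as hypersurfaces in $\R^{2n}$ \cite{Vi}, overtwisted manifolds \cite{AH,Ho93}, and many connected sums \cite{GZ}. It is open in general, even for boundaries of Liouville domains (see the discussion in \cite{Ga}).

Our goal is to prove the conjecture whenever $\xi$ is invariant under a non-trivial circle action. In fact one symmetry of finite order suffices, provided that it is contact isotopic to the identity. For a circle-invariant form, closed orbits are found at critical points of the moment map. The problem is to find them for all of the other forms. We make no claim about contact manifolds without such symmetries.

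\subsection{Setup for the main results}

Throughout, $(M,\xi)$ is closed, connected, and cooriented, with $\dim M=2n-1$. We write $\Cont_0(M,\xi)$ for the group of contactomorphisms which are contact isotopic to the identity. Closed Reeb orbits may be multiply covered. We call $\xi$ \emph{hypertight} if it has a contact form with no contractible closed Reeb orbit.

Let $g\in\Cont_0(M,\xi)$ have prime order $p$. A \emph{$g$-loop} is a smooth family of contactomorphisms $\psi_t$, $t\in\R$, for which
\begin{equation}\label{Eq:Loop}
\psi_0=\Id,\qquad \psi_{t+1/p}=\psi_t\circ g .
\end{equation}
To construct one, take an isotopy from $\Id$ to $g$ over $[0,1/p]$ which is constant near the endpoints, and extend it by \eqref{Eq:Loop}. A $g$-loop is $1$-periodic. Its \emph{trace} is the free homotopy class of the loop $t\mapsto\psi_t(y)$, $t\in\R/\Z$, which does not depend on $y\in M$.

\subsection{Statement of the main results}

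\begin{thm}\label{Thm:Main}
If $\Cont_0(M,\xi)$ contains a non-trivial element of finite order, then every contact form for $\xi$ has a closed Reeb orbit.
\end{thm}

Some power of such an element has prime order. So Theorem \ref{Thm:Main} follows from the next statement, which also locates the orbit.

\begin{thm}\label{Thm:Class}
Let $g\in\Cont_0(M,\xi)$ have prime order and let $\gamma$ be the trace of a $g$-loop. Then every contact form for $\xi$ has a closed Reeb orbit which is contractible or lies in one of the classes $\gamma^{\pm1}$.
\end{thm}

There is no hypothesis on fillings, on $c_1(\xi)$, on the fixed points of $g$, or on non-degeneracy.

\begin{cor}\label{Cor:Lie}
Suppose that a non-trivial compact connected Lie group $G$ acts effectively by contactomorphisms on $(M,\xi)$, or on a connected finite cover of it. Then every contact form for $\xi$ has a closed Reeb orbit. If $G$ is non-abelian or some stabilizer is infinite, then there is a contractible one.
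\end{cor}

Read in the other direction, Theorem \ref{Thm:Class} restricts symmetries.

\begin{cor}\label{Cor:Hypertight}
Suppose that $(M,\xi)$ is hypertight.
\begin{enumerate}
\item If $\pi_1(M)$ has trivial center, then $\Cont_0(M,\xi)$ is torsion-free.
\item A compact connected Lie group acting effectively by contactomorphisms is a torus, and its orbit maps are injective on $\pi_1$.
\end{enumerate}
\end{cor}

The closest earlier work is that of Albers, Fuchs, and Merry \cite{AFM}, who obtain closed Reeb orbits from loops of contactomorphisms, in particular from positive loops. This covers circle actions transverse to $\xi$. A general circle action is not positive, and it may be contractible as a loop in $\Cont_0(M,\xi)$, so that invariants of its homotopy class do not detect it. For free actions one can produce holomorphic spheres by capping the regions where the moment map is positive and negative, as in \cite{BGM,MNW}. Finite stabilizers make such caps singular, and a single element of finite order provides no caps.

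On the symplectic side, McDuff \cite{Mc} showed that closed manifolds with Hamiltonian circle actions are uniruled. Polterovich \cite{Po} and Atallah--Shelukhin \cite{AS} excluded Hamiltonian torsion under hypotheses which limit holomorphic spheres. Our theorems are contact counterparts of these results.

\subsection{Strategy of the proof}

Our argument has a parallel in Avdek's study \cite{Av} of the $\R$-invariant contact structure near a convex hypersurface. He shows that the contact homology is the derived tensor product of two augmentations. Over $\C$, this product is non-zero exactly when the augmentations are homotopic. The homotopies are encoded by a cylinder object, which he builds geometrically from redundant copies of the dividing set. Holomorphic curves are then confined to regions where they are understood, and need not be counted directly.

Here we compare a contact form with its translates. Suppose that $\alpha$ has no closed Reeb orbits. Then $\alpha$ behaves like an augmentation, and so do the forms $g^k_*\alpha$. The contact homology algebra is the ground field, so Avdek's criterion suggests that these augmentations are homotopic. We need the homotopies to be coherent, so that $\alpha$ can be used as if it were $g$-invariant. We build them geometrically, by stacking redundant necks in one symplectization. Contact homology serves only as an analogy, and the proof uses no virtual techniques. It has three steps.
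\begin{enumerate}
\item A holomorphic curve of bounded action cannot cross a long neck modeled on some $g^k_*\alpha$ (Lemma \ref{Lemma:Blocking}).
\item A $\Z/p$-equivariant family of perturbed Cauchy--Riemann equations on $S^2$, parameterized by a suitable sphere, has a solution which sends $p$ symmetrically placed points into any given open set (Lemma \ref{Lemma:Existence}).
\item There is an equivariant family of stacks in which every member contains a neck as in (1). We apply (2) to this family and stretch along the $g$-loop. The necks force the limit to be an orbit $t\mapsto\psi_t(y)$, so that $y$ and $g(y)$ lie in the same small set. This is a contradiction.
\end{enumerate}
Step (1) is a variant of Hofer's method for detecting Reeb orbits \cite{Ho93}. The constraints in (2) are those used to define quantum Steenrod operations \cite{Fu,Wi}, whose dynamical applications include \cite{AS,Sh}. The stretching argument in (3) goes back to \cite{Ho88}.

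\subsection{Outline}

\S\ref{Sec:Topology} contains the equivariant topology and \S\ref{Sec:Prelim} fixes geometric conventions. Steps (1), (2), and (3) occupy \S\ref{Sec:Necks}, \S\ref{Sec:Spheres}, and \S\ref{Sec:Stack}. In \S\ref{Sec:Applications} we prove the corollaries and test the statements on examples.

\section{Equivariant topology}\label{Sec:Topology}

\subsection{The parameter sphere}

Fix a prime $p$ and let
\[
V=\Big\{v=(v_k)_{k\in\Z/p}\ :\ v_k\in\C^n,\ \sum_k v_k=0\Big\}.
\]
Let $\Sph$ be the unit sphere in $V\oplus\C$, so that $\dim\Sph=2n(p-1)+1$. We write its points as $w=(v,\eta)$. A generator $\zeta$ of $\Z/p$ acts by
\[
\zeta(v,\eta)=\big((v_{k+1})_k,\ e^{2\pi i/p}\eta\big).
\]
This map is complex linear, so it preserves the orientation of $\Sph$. It has no fixed point on $\Sph$ and $p$ is prime, so the action is free. The subset $\Sph_0=\{v=0\}$ is an invariant circle.

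\subsection{Two elementary lemmas}

\begin{lemma}\label{Lemma:NoBound}
The circle $\Sph_0$ is not the equivariant boundary of a compact oriented surface with a free, orientation-preserving $\Z/p$-action.
\end{lemma}

\begin{proof}
Let $\Zz$ be such a surface. Its quotient $\Zz'$ is compact and oriented with one boundary circle. The covering $\Zz\to\Zz'$ is classified by an element of $H^1(\Zz';\Z/p)$. This element is non-zero on $\partial\Zz'$ because $\Sph_0$ is connected. But $\partial\Zz'$ is null-homologous.
\end{proof}

\begin{lemma}\label{Lemma:Bumps}
There are smooth functions $\chi_1,\dots,\chi_m:\Sph\to[0,1]$ with the following properties.
\begin{enumerate}
\item For each $j$, the functions $\chi_j\circ\zeta^{-k}$, $k\in\Z/p$, have disjoint supports.
\item For each $w\in\Sph$ there are $j$ and $k$ with $\chi_j(\zeta^{-k}w)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the action is free, each point of $\Sph$ has a bump function which equals $1$ near that point and satisfies (1). By compactness, finitely many of these suffice.
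\end{proof}

\section{Geometric preliminaries}\label{Sec:Prelim}

Until the end of \S\ref{Sec:Stack}, we fix $g\in\Cont_0(M,\xi)$ of prime order $p$ and a $g$-loop $\psi_t$ with trace $\gamma$.

\subsection{The symplectization}

By averaging, choose a $g$-invariant contact form $\alpha_0$. Set
\[
X=\R_s\times M,\qquad \lambda=e^s\alpha_0,\qquad \omega=d\lambda .
\]
Hamiltonian vector fields are defined by $dH=\omega(\,\cdot\,,X_H)$. A contactomorphism $\phi$ with $\phi^*\alpha_0=e^f\alpha_0$ has the lift
\[
\widehat\phi(s,y)=(s-f(y),\phi(y)),
\]
which preserves $\lambda$. In particular $\widehat g(s,y)=(s,g(y))$. The isotopy $\widehat\psi_t$ is generated by
\[
H_t=e^sh_t,\qquad h_t=\alpha_0\big((\partial_t\psi_t)\circ\psi_t^{-1}\big).
\]
Equation \eqref{Eq:Loop} implies that $H_{t+1/p}=H_t$.

\subsection{Almost complex structures}

Let $J_i$ be $\omega$-compatible almost complex structures and let $f_i$ be a partition of unity on $X$. We write $[\sum f_iJ_i]$ for the compatible structure obtained by polar decomposition from the metric $\sum f_i\,\omega(\cdot,J_i\cdot)$. It equals $J_i$ where $f_i=1$, depends smoothly on parameters, and is natural under symplectomorphisms. In the same way, averaging a metric gives a $g$-invariant, $d\alpha_0$-compatible complex structure $I$ on $\xi$.

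Every contact form inducing the coorientation of $\xi$ can be written as $\alpha_b=e^b\alpha_0$ with $b\in C^\infty(M)$. Let $R_b$ be its Reeb field and let $s_b=s-b$. In the coordinates $(s_b,y)$ we have $\lambda=e^{s_b}\alpha_b$. Using these coordinates, define a translation-invariant, $\omega$-compatible structure $J_b$ by
\[
J_b\,\partial_{s_b}=R_b,\qquad J_b|_\xi=I .
\]
Since $\alpha_0$ and $I$ are invariant,
\begin{equation}\label{Eq:Natural}
g_*\alpha_b=\alpha_{b\circ g^{-1}},\qquad \widehat g_*J_b=J_{b\circ g^{-1}} .
\end{equation}

\subsection{Standard analysis}

Besides the Fredholm theory and orientations of \cite[Chapters 3, 8 and Appendices A, C]{MS}, we use the following facts.
\begin{enumerate}
\item[(F1)] \emph{Monotonicity} \cite[\S4.3]{Si}. For a compact subset of an almost Hermitian manifold there are $r_0,\kappa_0>0$ with the following property. Let $x$ lie in the subset and let $r\leq r_0$. A non-constant, compact, connected holomorphic curve through $x$ whose boundary lies outside the ball $B(x,r)$ has area at least $\kappa_0r^2$ in that ball.
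\item[(F2)] \emph{Removal of singularities} \cite[Theorem 4.1.2]{MS}. A punctured disk in $X$ which is holomorphic for a compatible $J$, and has finite energy and relatively compact image, extends over the puncture.
\item[(F3)] \emph{Compactness} \cite[\S4.2, \S B.4]{MS}. Consider solutions of perturbed Cauchy--Riemann equations whose data are compatible with $\omega$ and lie in a $C^\infty$-compact family. If their energies are bounded and their images lie in a compact subset of $X$, then all of their derivatives are uniformly bounded. Indeed, a failure of the gradient bound would produce a non-constant holomorphic sphere, and $\omega$ is exact.
\end{enumerate}

\section{Reeb dynamics and long necks}\label{Sec:Necks}

In this section $b\in C^\infty(M)$ is arbitrary.

\subsection{Actions of slices}

\begin{defn}
A \emph{neck curve} for $\alpha_b$ over $(c_-,c_+)$ is a proper $J_b$-holomorphic map
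\[
u:\Omega\to\{c_-<s_b<c_+\}.
\]
Here $(\Omega,\jmath)$ is a Riemann surface without boundary, possibly disconnected or empty.
\end{defn}

Write $u=(a,\bar u)$ with $a=s_b\circ u$. The Cauchy--Riemann equation gives
\[
\bar u^*\alpha_b=-da\circ\jmath,\qquad \bar u^*d\alpha_b\geq0 .
\]
For a regular value $c$ of $a$, the \emph{slice} $\Gamma_c=a^{-1}(c)$ is a closed $1$-manifold, which we orient as the boundary of $\{a\leq c\}$. The form $\bar u^*\alpha_b$ is positive along it. Hence the \emph{action}
\[
\Act(c)=\int_{\Gamma_c}\bar u^*\alpha_b=e^{-c}\int_{\Gamma_c}u^*\lambda
\]
is non-negative, and vanishes only if $\Gamma_c$ is empty. For regular values $c<c'$, Stokes' theorem gives
\begin{align}
\Act(c')-\Act(c)&=\int_{\{c\leq a\leq c'\}}\bar u^*d\alpha_b\ \geq\ 0,\label{Eq:Monotone}\\
\int_{\{c\leq a\leq c'\}}u^*\omega&=e^{c'}\Act(c')-e^c\Act(c)\ \geq\ (e^{c'}-e^c)\Act(c).\notag
\end{align}
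Suppose that $c_+$ is finite. Letting $c\to c_+-1$ and $c'\to c_+$ in the second line and then applying the first, we obtain
\begin{equation}\label{Eq:EnergyAction}
\int_\Omega u^*\omega\leq E\quad\implies\quad \Act(c)\leq e^{1-c_+}E\ \text{ for all regular } c<c_+-1 .
\end{equation}

\subsection{A blocking lemma}

\begin{lemma}\label{Lemma:Blocking}
Let $\Cl$ be a set of free homotopy classes of loops in $M$, none of which contains a closed orbit of $R_b$. For every $A>0$ there is an $\ell\geq4$ with the following property. Let $u$ be a neck curve for $\alpha_b$ over an interval of length at least $\ell$. Suppose that for all regular values $c$ we have $\Act(c)\leq A$, and that $\bar u$ maps each component of $\Gamma_c$ to a loop whose class lies in $\Cl$. Then $a$ omits some value in the interval.
\end{lemma}

\begin{proof}
After translating and restricting, we may take the interval to be $(0,\ell)$. Suppose that $a$ is onto. We use the metric $ds_b^2+\alpha_b^2+d\alpha_b(\cdot,I\cdot)$. The constants $\hbar$, $T_0$, $\kappa$ below depend only on $b$ and $I$.

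First we bound the action from below. Choose regular values
\[
c_0\in(0,\tfrac12),\qquad c_1\in(1,\tfrac32),\qquad c\in(2,3).
\]
Applying (F1) at a point of $\Gamma_{c_1}$ shows that the part of the curve over $[c_0,c]$ has area at least $4\hbar$, for some $\hbar>0$. This area equals
\[
\int_{\{c_0\leq a\leq c\}}\big(da\wedge\bar u^*\alpha_b+\bar u^*d\alpha_b\big)=\int_{c_0}^c\Act(c')\,dc'+\Act(c)-\Act(c_0)\leq4\Act(c).
\]
By \eqref{Eq:Monotone}, it follows that $\Act(c)\geq\hbar$ for all regular $c>2$.

Next we choose a good slice. Parameterize each component of a slice $\Gamma_c$ by integrating $\bar u^*\alpha_b$. This gives loops $y:\R/T\Z\to M$ with $\alpha_b(\dot y)=1$, whose periods $T$ add up to $\Act(c)$. Let
\[
\delta(y)=\int_0^T|\dot y-R_b(y)|^2\,dt,
\]
and let $\delta(c)$ be the sum of the $\delta(y)$ over the components of $\Gamma_c$. If $Y$ is tangent to $\Gamma_c$ with $\bar u^*\alpha_b(Y)=1$, then
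\[
da(-\jmath Y)=1,\qquad \bar u^*d\alpha_b(-\jmath Y,Y)=|\dot y-R_b(y)|^2 .
\]
So the coarea formula and \eqref{Eq:Monotone} give $\int_2^\ell\delta(c)\,dc\leq A$. Fix a regular value $c>2$ with $\delta(c)\leq A/(\ell-2)$.

We claim that there are $T_0,\kappa>0$ such that every loop with $T\leq T_0$ has $\delta(y)\geq\kappa T$. Cover $M$ by finitely many flow boxes, each carrying a function $f$ with $df(R_b)=1$ and $|df|\leq C$. If $\delta(y)\leq T$, then $y$ has length at most $2T$. So it lies in one flow box when $T_0$ is small. By the Cauchy--Schwarz inequality,
\[
0=\int_0^Tdf(\dot y)\,dt\geq T-C\sqrt{T\delta(y)} .
\]
This proves the claim with $\kappa=\min(1,C^{-2})$.

If all components of $\Gamma_c$ had period at most $T_0$, then $\delta(c)\geq\kappa\hbar$, which fails for large $\ell$. Hence some component $y$ satisfies
\[
T_0\leq T\leq A,\qquad \delta(y)\leq A/(\ell-2).
\]
If the lemma were false, we would obtain such loops for a sequence $\ell\to\infty$. After rescaling their domains to $\R/\Z$, they are bounded in $W^{1,2}$. A subsequence converges uniformly to a loop $y_\infty$, with periods converging to some $T_\infty\geq T_0$. The limit solves $\dot y_\infty=T_\infty R_b(y_\infty)$ weakly, so it is a closed Reeb orbit. It is homotopic to the loops which approximate it, so its class lies in $\Cl$. This contradicts the hypothesis on $\Cl$.
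\end{proof}

\section{Perturbed holomorphic spheres with symmetric constraints}\label{Sec:Spheres}

\subsection{Symmetric data}

We will prove Theorem \ref{Thm:Class} by contradiction.

\begin{assump}\label{Assump:NoOrbit}
In \S\ref{Sec:Spheres} and \S\ref{Sec:Stack} we fix $b\in C^\infty(M)$ such that $\alpha_b$ has no closed Reeb orbit in any class of the set $\Cl=\{1,\gamma,\gamma^{-1}\}$. Here $1$ is the class of contractible loops.
\end{assump}

View the Riemann sphere as
\[
\Sigma=(\R_\tau\times(\R/\Z)_t)\cup\{\pm\infty\},\qquad \jmath\,\partial_\tau=\partial_t .
\]
Let $\varrho(\tau,t)=(\tau,t+1/p)$ and $z_k=(0,k/p)$.

\begin{defn}
A \emph{symmetric datum} is a smooth family $(J_{w,z},\nu_{w,z})$, indexed by $(w,z)\in\Sph\times\Sigma$, of $\omega$-compatible almost complex structures $J_{w,z}$ and linear maps $\nu_{w,z}$ from $T_z\Sigma$ to vector fields on $X$, such that
\begin{enumerate}
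\item $J_{w,z}=J_b$ and $\nu_{w,z}=0$ outside a fixed compact subset of $X$, and
\item $J_{\zeta w,z}=J_{w,\varrho z}$ and $\nu_{\zeta w}=\varrho^*\nu_w$.
\end{enumerate}
A \emph{solution} is a pair $(w,u)$, where $u:\Sigma\to X$ is null-homotopic and satisfies
\begin{equation}\label{Eq:CR}
(du-\nu_w)^{0,1}=0
\end{equation}
with respect to the $J_{w,z}$.
\end{defn}

By (2), the map $(w,u)\mapsto(\zeta w,u\circ\varrho)$ generates a free $\Z/p$-action on the set of solutions. No action on $X$ is involved, so it does not matter that $J_b$ fails to be $\widehat g$-invariant.

\subsection{Confinement}

\begin{lemma}\label{Lemma:Confine}
Given $c_-<c_+$ and $E>0$, there is a compact subset $X_0\subset X$ with the following property. Let $u:\Sigma\to X$ be a smooth map which meets $\{c_-\leq s_b\leq c_+\}$ and is $J_b$-holomorphic over the complement of this set. If the integral of $u^*\omega$ over $\{s_b\circ u<c_-\}$ is at most $E$, then $u(\Sigma)\subset X_0$.
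\end{lemma}

\begin{proof}
The map $u$ restricts to a neck curve over $(c_+,\infty)$. Its slices are empty for large $c$, and so by \eqref{Eq:Monotone} they are empty for all regular $c>c_+$. Since $\Sigma$ is connected, $s_b\circ u\leq c_+$.

The map $u$ also restricts to a neck curve over $(-\infty,c_-)$. Equation \eqref{Eq:EnergyAction} bounds the actions of its slices below $c_--1$. The components of these slices map to contractible loops, because they lie in a sphere. By Lemma \ref{Lemma:Blocking}, the function $s_b\circ u$ omits a value in $(c_--1-\ell,c_--1)$, where $\ell$ depends only on $E$ and $c_-$. Therefore $s_b\circ u\geq c_--1-\ell$.
\end{proof}

\subsection{Existence of constrained solutions}

\begin{lemma}\label{Lemma:Existence}
For every symmetric datum and every non-empty open set $U\subset X$, there is a solution $(w,u)$ with $u(z_k)\in U$ for all $k\in\Z/p$.
\end{lemma}

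\begin{proof}
Suppose not. Let $\varphi$ be an embedding of the closed ball of radius $2$ in $\C^n$ into $U$. For $w=(v,\eta)$ we impose the constraints
\begin{equation}\label{Eq:Constraint}
u(z_k)=\varphi(v_k),\qquad k\in\Z/p .
\end{equation}
These are preserved by the $\Z/p$-action. Choose a path of symmetric data, indexed by $r\in[0,1]$, which equals $(J_b,0)$ for $r\leq\frac12$ and equals the given datum for $r=1$. Such a path is obtained by scaling $\nu$ and interpolating the almost complex structures. Let $\Zz$ be the set of triples $(r,w,u)$ such that $(w,u)$ is a solution for the $r$th datum satisfying \eqref{Eq:Constraint}. By assumption, $\Zz$ has no points with $r=1$.

\emph{Compactness.} We have $\int_\Sigma u^*\omega=0$ by exactness, and $\bar\partial_Ju=\nu^{0,1}$ is uniformly bounded. The pointwise identity
\[
\tfrac12|du|^2\,d\mathrm{vol}=u^*\omega+|\bar\partial_Ju|^2\,d\mathrm{vol}
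\]
then bounds the energy. By \eqref{Eq:Constraint} and Lemma \ref{Lemma:Confine}, all images lie in one compact set. So $\Zz$ is compact by (F3). These estimates are uniform under small changes of $\nu$ supported in the image of $\varphi$. After such a change, $\Zz$ is still compact and still has no points with $r=1$.

\emph{The boundary.} For $r\leq\frac12$, the map $u$ is holomorphic and hence constant. Then \eqref{Eq:Constraint} forces the $v_k$ to be equal, so that $v=0$ and $u\equiv\varphi(0)$. Thus this part of $\Zz$ is $[0,\frac12]\times\Sph_0$. At a constant map, the linearization of \eqref{Eq:CR} is the standard $\bar\partial$ operator on a trivial bundle. It is onto, and its kernel consists of the constant sections. In the chart $\varphi$, the linearization of \eqref{Eq:Constraint} restricts to the isomorphism
\[
\C^n\oplus V\to(\C^n)^p,\qquad (\dot u,\dot v)\mapsto(\dot u-\dot v_k)_k .
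\]
So this part of $\Zz$ is cut out transversely.

\emph{Transversality.} We allow perturbations of $\nu$ which satisfy the symmetry condition, vanish for $r\leq\frac12$, and are supported in the image of $\varphi$. Consider a point $(r,w,u)$ of the universal solution space with $r>\frac12$. Restrict the linearization of \eqref{Eq:CR} to sections of $u^*TX$ which vanish at the $z_k$. A non-zero element of the annihilator of its image solves the adjoint equation on $\Sigma\setminus\{z_k\}$. By unique continuation, it does not vanish on any open set. Now $u$ maps a neighborhood of $z_0$ into the interior of the image of $\varphi$. Since $\Z/p$ acts freely on $\Sph$, symmetry places no restriction on the perturbation at the single parameter $w$. Hence some perturbation pairs non-trivially with this element.

It follows that the universal linearization of \eqref{Eq:CR} is onto even on sections vanishing at the $z_k$. Therefore the universal linearization of the pair \eqref{Eq:CR}, \eqref{Eq:Constraint} is onto. By the Sard--Smale theorem, a small generic perturbation makes $\Zz$ a compact manifold with boundary $\Sph_0$. Since $u$ is null-homotopic, its Fredholm index is $2n$, and
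\[
\dim\Zz=1+\dim\Sph+2n-2np=2 .
\]

\emph{Orientation.} The determinant line of a real Cauchy--Riemann operator over a closed surface has a canonical orientation, which is preserved by the biholomorphism $\varrho$. The map $\zeta$ preserves the orientation of $\Sph$. Permuting the factors of $X^p$ preserves orientation because $\dim X$ is even. Thus $\Zz$ is oriented and its free $\Z/p$-action preserves the orientation. This contradicts Lemma \ref{Lemma:NoBound}.
\end{proof}

\section{Stacks of necks and the proof of the main theorems}\label{Sec:Stack}

We now construct symmetric data for which the conclusion of Lemma \ref{Lemma:Existence} leads to a contradiction.

\subsection{An equivariant family of stacks}

Using the functions of Lemma \ref{Lemma:Bumps}, define
\[
b_j(w)=\sum_{k\in\Z/p}\chi_j(\zeta^{-k}w)\,b\circ g^{-k}\in C^\infty(M),\qquad j=1,\dots,m .
\]
Let $B=\max|b|$. The $b_j$ have the following properties.
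\begin{enumerate}
\item[(B1)] $|b_j(w)|\leq B$.
\item[(B2)] $b_j(\zeta w)=b_j(w)\circ g^{-1}$.
\item[(B3)] For each $w$ there are $j$ and $k$ with $\alpha_{b_j(w)}=g^k_*\alpha_b$.
\end{enumerate}

The order of the following choices is important. Take $B'$ such that $|s\circ\widehat\psi_t-s|\leq B'$ for all $t$, and set
\begin{equation}\label{Eq:Constants}
E=2e^{B'+1}\max_{t,y}|h_t(y)|,\qquad A=e^{(2B+3)m}E .
\end{equation}
Since $g$ is isotopic to the identity, none of the forms $g^k_*\alpha_b$ has a closed Reeb orbit with class in $\Cl$. Choose $\ell$ so that Lemma \ref{Lemma:Blocking} holds, with the action bound $A$, for all $p$ of these forms.

Set $c_1=-B$ and $c_{j+1}=c_j-\ell-2B-2$. For $j=1,\dots,m$, define the $j$th \emph{neck} to be
\[
N_j(w)=\{c_j-\ell-1<s-b_j(w)<c_j\}.
\]
By (B1), it lies over the interval $I_j=[c_j-\ell-1-B,\,c_j+B]$ in the $s$-coordinate. The $I_j$ are contained in $(-\infty,0]$, and consecutive ones are separated by gaps of length $1$. Let $s_*=\min I_m-1$.

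Choose functions $f_j(s)\in[0,1]$ with disjoint compact supports in $\{s>s_*\}$, such that $f_j=1$ on $I_j$. Writing $J_0$ for the structure associated to $\alpha_0$, define
\[
J^w=\Big[\sum_jf_jJ_{b_j(w)}+\Big(1-\sum_jf_j\Big)J_0\Big].
\]
Then $J^w=J_{b_j(w)}$ on $N_j(w)$, and $J^w=J_0$ on $\{s\leq s_*\}$. By (B2) and \eqref{Eq:Natural},
\begin{equation}\label{Eq:Equivariant}
J^{\zeta w}=\widehat g_*J^w .
\end{equation}

Since $g\neq\Id$, there is a non-empty open set $U_0\subset M$ whose closure is disjoint from its image under $g$. Set
\[
\Oo=\{s_*-3<s<0\},\qquad U=(s_*-2,s_*-1)\times U_0 .
\]
So $\Oo$ contains all of the necks, the set $U$ lies beneath them, and
\begin{equation}\label{Eq:Displace}
\widehat g(\overline U)\cap\overline U=\emptyset .
\end{equation}

\subsection{Stretching along the loop}

Let $\theta(s)\in[0,1]$ equal $1$ on $[s_*-3-B',B']$ and have compact support in $\{s<B'+1\}$. Set $K_t=\theta H_t$. Although $\theta$ depends on $\ell$, Equation \eqref{Eq:Constants} gives $|K_t|\leq E/2$.

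Let $\rho:\R\to[0,1]$ be smooth and non-increasing, with $\rho=1$ on $(-\infty,0]$ and $\rho=0$ on $[1,\infty)$. For $L\geq1$, let $\rho_L(\tau)=\rho(|\tau|-L)$ and define
\[
J_{w,(\tau,t)}=\big[\rho_L\theta\,(\widehat\psi_t)_*J^w+(1-\rho_L\theta)J_b\big],\qquad \nu=\rho_LX_{K_t}\otimes dt .
\]
These data equal $(J_b,0)$ near the poles of $\Sigma$ and outside a compact subset of $X$. By \eqref{Eq:Loop} and \eqref{Eq:Equivariant},
\[
(\widehat\psi_{t+1/p})_*J^w=(\widehat\psi_t)_*J^{\zeta w},\qquad K_{t+1/p}=K_t .
\]
So we have defined a symmetric datum for each $L$.

Lemma \ref{Lemma:Existence} provides solutions $(w_L,u_L)$ with $u_L(z_k)\in U$ for all $k$. Equation \eqref{Eq:CR} now reads
\begin{equation}\label{Eq:Floer}
\partial_\tau u_L+J\big(\partial_tu_L-\rho_LX_{K_t}\big)=0 .
\end{equation}
It implies that
\[
|\partial_\tau u_L|^2=\omega(\partial_\tau u_L,\partial_tu_L)-\rho_L\,\partial_\tau\big(K_t(u_L)\big).
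\]
Integrating by parts and using the exactness of $\omega$, we find
\[
\int|\partial_\tau u_L|^2\,d\tau\,dt=\int\rho_L'\,K_t(u_L)\,d\tau\,dt\leq E .
\]
By Lemma \ref{Lemma:Confine}, the images of the $u_L$ lie in a compact set independent of $L$.

By (F3), along a sequence $L\to\infty$ we have $w_L\to w$ and $u_L\to u$ in $C^\infty_{\mathrm{loc}}(\R\times\R/\Z)$. The limit solves \eqref{Eq:Floer} at the parameter $w$, with $\rho_L$ replaced by $1$. It has relatively compact image, bounded derivatives of all orders, and the following properties.
\begin{enumerate}
\item[(U1)] $\int|\partial_\tau u|^2\,d\tau\,dt\leq E$. Consequently $\partial_\tau u\to0$ uniformly as $|\tau|\to\infty$.
\item[(U2)] $u(z_k)\in\overline U$ for all $k$.
\item[(U3)] The loop $u(0,\cdot)$ is contractible, being a uniform limit of contractible loops.
\end{enumerate}

\subsection{The limit in the moving frame}

Define
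\[
\widetilde u(\tau,t)=\widehat\psi_t^{-1}\big(u(\tau,t)\big).
\]
If $\widetilde u(\tau,t)\in\Oo$, then $\theta=1$ near $u(\tau,t)$ by the choice of $B'$. Therefore
\[
\partial_\tau\widetilde u+J^w\partial_t\widetilde u=0,\qquad \widetilde u^*\omega=|\partial_\tau u|^2\,d\tau\wedge dt\qquad\text{on }\widetilde u^{-1}(\Oo).
\]

\begin{lemma}\label{Lemma:Proper}
By adding at most the two poles to $\widetilde u^{-1}(\Oo)$, we obtain an open set $\Omega\subset\Sigma$ over which $\widetilde u$ extends to a proper $J^w$-holomorphic map $\Omega\to\Oo$. We have $\int_\Omega\widetilde u^*\omega\leq E$. Every embedded circle in $\Omega$ maps to a loop whose class lies in $\Cl$.
\end{lemma}

\begin{proof}
Suppose that $\widetilde u(\tau_i,t_i)\to x\in\Oo$, with $\tau_i$ increasing to $+\infty$. Over $\Oo$ we have $|\partial_t\widetilde u|=|\partial_\tau\widetilde u|$. So by (U1), the loops $\widetilde u(\tau_i,\cdot)$ converge uniformly to $x$.

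Fix a small $r$ with $B(x,4r)\subset\Oo$. For large $i$, these loops lie in $B(x,r)$. If the cylinder over $[\tau_i,\tau_{i+1}]$ leaves $B(x,3r)$, then it passes through a point $x'$ at distance $2r$ from $x$. Its boundary avoids $B(x',r)$, so by (F1) its energy is at least $\kappa_0r^2$. By (U1), this happens for only finitely many $i$. As $r$ was arbitrary, $\widetilde u\to x$ as $\tau\to+\infty$. Then $\widetilde u$ extends over this pole by (F2), and we include the pole in $\Omega$.

The pole $-\infty$ is treated in the same way. Near a pole which has not been included, $\widetilde u$ eventually avoids each compact subset of $\Oo$. This proves properness, and the energy bound is (U1).

An embedded circle in $\Omega$ can be pushed off the poles. Within $\R\times\R/\Z$, it is then either null-homotopic or homotopic to $\{\tau=0\}$ with one of its orientations. By (U3), the loop $\widetilde u(0,\cdot)$ is homotopic to a loop of the form $t\mapsto\widehat\psi_t^{-1}(x)$, whose class is $\gamma^{-1}$.
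\end{proof}

The map $\widetilde u$ restricts to a neck curve in each $N_j(w)$. We write $\Act_j(c)$ for the actions of its slices. The next lemma shows that action can grow only across the gaps between necks, whose sizes do not depend on $\ell$.

\begin{lemma}\label{Lemma:Action}
For all $j$ and all regular $c\in(c_j-\ell-1,c_j-1)$, we have $\Act_j(c)\leq A$.
\end{lemma}

\begin{proof}
Let $A_j$ be the supremum of $\Act_j(c)$ over these values of $c$. Equation \eqref{Eq:EnergyAction} gives $A_1\leq e^{B+1}E$. For $j<m$, choose regular values
\[
c\in(c_j-\ell-1,\,c_j-\ell),\qquad c'\in(c_{j+1}-1,\,c_{j+1})
\]
for the $j$th and $(j+1)$st neck curves, respectively. The corresponding hypersurfaces bound a compact subset of $\Oo$. Its preimage is a compact surface on which $\widetilde u^*\omega\geq0$. By Stokes' theorem,
\[
e^{c'}\Act_{j+1}(c')\leq e^c\Act_j(c).
\]
Since $c-c'\leq2B+3$, Equation \eqref{Eq:Monotone} gives $A_{j+1}\leq e^{2B+3}A_j$. The lemma now follows from \eqref{Eq:Constants}.
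\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorems \ref{Thm:Main} and \ref{Thm:Class}]
Suppose that Theorem \ref{Thm:Class} fails, so that Assumptions \ref{Assump:NoOrbit} hold for some $b$. Construct $w$ and $\widetilde u$ as above. By (B3), some neck $N_j(w)$ is modeled on a form $g^k_*\alpha_b$. Lemmas \ref{Lemma:Proper} and \ref{Lemma:Action} verify the hypotheses of Lemma \ref{Lemma:Blocking} for the curve in this neck, over the interval $(c_j-\ell-1,c_j-1)$. Hence $\widetilde u(\Omega)$ avoids a hypersurface $\{s-b_j(w)=c\}$ in $N_j(w)$.

Since $J^w=J_0$ on $\{s\leq s_*\}$, the map $\widetilde u$ also restricts to a neck curve for $\alpha_0$ over $(s_*-3,s_*)$. Choose a regular value $c_0\in(s_*-3,s_*-2)$ for this curve, and let
\[
D=\{s\geq c_0,\ s-b_j(w)\leq c\}\subset\Oo .
\]
The preimage $\Omega_D\subset\Omega$ of $D$ is a compact surface. Its only boundary is the slice at $c_0$, with the reversed orientation. Therefore
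\[
0\leq\int_{\Omega_D}\widetilde u^*\omega=-e^{c_0}\Act(c_0)\leq0 .
\]
So this slice is empty and $d\widetilde u=0$ on $\Omega_D$. In particular, $\Omega_D$ is open and closed in $\Sigma$. It contains $z_0$, because $\widetilde u(z_0)=u(z_0)\in\overline U\subset D$ by (U2).

We conclude that $\Omega_D=\Sigma$ and that $\widetilde u$ is a constant $x$. Thus $u(\tau,t)=\widehat\psi_t(x)$. By (U2), both $x=u(z_0)$ and $\widehat g(x)=u(z_1)$ lie in $\overline U$. This contradicts \eqref{Eq:Displace} and proves Theorem \ref{Thm:Class}. Theorem \ref{Thm:Main} follows by passing to a power of prime order.
\end{proof}

\section{Applications and examples}\label{Sec:Applications}

\subsection{Compact group actions}

Let $\phi_t$, $t\in\R/\Z$, be a non-trivial contact circle action. Its kernel is finite, so there is a prime $p$ for which $g=\phi_{1/p}$ has order $p$. Then $\phi_t$ is a $g$-loop, whose trace is the class of the orbits of the action.

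\begin{proof}[Proof of Corollary \ref{Cor:Lie}]
Closed Reeb orbits in a cover project to closed Reeb orbits, and contractible ones project to contractible ones. So we may assume that $G$ acts on $M$. For the first statement, apply Theorem \ref{Thm:Class} to any circle in $G$.

For the second, it suffices to find a circle action with trivial trace. If $G$ is non-abelian, there is a non-trivial homomorphism $SU(2)\to G$. We restrict it to a maximal torus of $SU(2)$, which is a contractible loop. If some stabilizer is infinite, then it contains a circle, and this circle has a constant orbit.
\end{proof}

Corollary \ref{Cor:Lie} applies to all invariant contact structures on principal circle bundles \cite{DG}. These include the quotients $S^1\times W$ of the neighborhoods of convex hypersurfaces studied in \cite{Av}, whether or not the two augmentations are homotopic. They also include the Bourgeois manifolds \cite{Bo}. Among non-free actions, the corollary covers all contact toric manifolds \cite{Le}. It also covers contact manifolds obtained from circle-invariant ones by any equivariant surgery, with no condition on the attaching spheres.

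\subsection{Hypertight manifolds}

\begin{proof}[Proof of Corollary \ref{Cor:Hypertight}]
By Theorem \ref{Thm:Class}, every $g$-loop on a hypertight manifold has non-trivial trace. The path traced by a point under a loop of diffeomorphisms is central in $\pi_1(M)$. So if the center is trivial, then $\Cont_0(M,\xi)$ has no element of prime order. This proves (1).

In (2), the group is a torus by Corollary \ref{Cor:Lie}. Each non-zero element of its fundamental group is represented by a non-trivial homomorphism from the circle. The resulting circle action is non-trivial, so its trace is non-trivial.
\end{proof}

For example, let $Q$ be a closed, negatively curved manifold with $\dim Q\geq3$. It has no contractible closed geodesics, so its unit cotangent bundle $S^*Q$ is hypertight. The group $\pi_1(S^*Q)=\pi_1(Q)$ has trivial center. Hence $\Cont_0(S^*Q)$ is torsion-free. This is not a consequence of smooth topology. If $Q$ is complex hyperbolic, then multiplication by unit complex numbers gives a free smooth circle action on $S^*Q$.

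\subsection{Checks on the statements}

The classes $\gamma^{\pm1}$ cannot be omitted from Theorem \ref{Thm:Class}. Consider $\R^3/\Z^3$ with the contact form
\[
\cos(2\pi z)\,dx+\sin(2\pi z)\,dy .
\]
Translation in $x$ is a contact circle action, and no Reeb orbit is contractible. The orbits in $\{z=0\}$ and $\{z=\frac12\}$ represent $\gamma$ and $\gamma^{-1}$.

Likewise, Corollary \ref{Cor:Hypertight}(1) does not extend to the full contactomorphism group. With $Q$ as above, any non-trivial isometry of $Q$ lifts to a non-trivial contactomorphism of $S^*Q$ of finite order.

\end{document}
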